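\documentclass[12pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=1in]{geometry}
\usepackage{hyperref}
\numberwithin{equation}{section}

\def\R{\mathbb R}\def\Z{\mathbb Z}\def\T{\mathbb T}\def\Q{\mathbb Q}\def\C{\mathbb C}
\def\SL{\mathrm{SL}}\def\Crit{\mathrm{Crit}}
\def\cN{\mathcal N}\def\cR{\mathcal R}\def\cC{\mathcal C}\def\cP{\mathcal P}\def\cA{\mathcal A}
\def\wt{\widetilde}
\def\eps{\varepsilon}
\DeclareMathOperator{\tr}{tr}\DeclareMathOperator{\Ad}{Ad}\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\im}{Im}\DeclareMathOperator{\re}{Re}\DeclareMathOperator{\sgn}{sgn}
\newcommand{\beq}{\begin{equation}}\newcommand{\eeq}{\end{equation}}
\renewcommand{\le}{\leqslant}\renewcommand{\ge}{\geqslant}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}
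\theoremstyle{definition}
\newtheorem{defi}[theorem]{Definition}

\title[Universality at critical energies]{On universality at the transition between ballistic transport and localization}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We prove that, for analytic one-frequency Schr\"odinger operators with frequency of bounded type, every critical energy of acceleration one lies in the universality class of the critical almost Mathieu operator. At such an energy, the spreading rate of wave packets and the local scaling of the density of states depend, up to constants, only on the frequency and the rotation number. The proof shows that the critical cocycles of acceleration one, modulo conjugacy and translation, form a compact subset of an explicit surface, on which renormalization is uniformly hyperbolic. For quadratic irrational frequencies, such as the golden mean, we obtain universal critical exponents and asymptotic self-similarity of the Hofstadter spectrum at a dense set of energies.
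\end{abstract}
\maketitle

\section{Introduction and main results}
We study the operators on $\ell^2(\Z)$ given by
\beq\label{h_def}
(H(x)\psi)(n)=\psi(n+1)+\psi(n-1)+v(x+n\alpha)\psi(n),\quad x\in\T=\R/\Z,
\eeq
where $v\in C^\omega(\T;\R)$ and $\alpha\in(0,1)$ is irrational. Let $\cN$ be the integrated density of states. Let $L(E,\eps)$ be the Lyapunov exponent of the transfer matrices $S_E(x+i\eps)$, where
$$
S_E(x)=\begin{pmatrix}E-v(x)&-1\\1&0\end{pmatrix},
$$
and put $L(E)=L(E,0)$.

Two dynamical regimes of \eqref{h_def} are linked by Aubry duality. Kachkovskiy \cite{K} showed that exponential dynamical localization \cite{JK} for the dual family forces strong ballistic transport for $H(x)$; see also \cite{GK}. In Avila's global theory \cite{Av}, these regimes belong to the supercritical and subcritical parts of the spectrum. The two parts are separated by the {\it critical} energies, where $L(E,\eps)=2\pi k|\eps|$ for small $\eps$, with an integer $k\ge1$ called the {\it acceleration}. Neither localization nor reducibility is available there.

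We consider critical energies of acceleration one. The basic example is the critical almost Mathieu, or Harper, operator $v(x)=2\cos2\pi x$, whose spectrum $\Sigma_\alpha$ consists of such energies. Since acceleration is upper semicontinuous, all critical energies of small analytic perturbations of this potential are also of this kind. So are those of the potentials $2\lambda\cos2\pi x/(1-b\cos2\pi x)$, $|b|<1$, which are standard models of a mobility edge \cite{GPD,WXYZZ}.

Since the work of Ostlund and Pandit \cite{OP}, the transition has been expected to be {\it universal}: its scaling laws should be governed by renormalization and should not depend on $v$. Numerical evidence can be found in \cite{HK,SS,KK,GACR}. For the golden mean, Koch \cite{Ko} gave a computer-assisted construction of periodic orbits of renormalization, which are conjectured to attract the Harper operator at the corresponding energies. For the Harper operator itself, there are bounds on transport \cite{BGS} and on the dimension of the spectrum \cite{BJK,QW}. We are not aware of an earlier proof of universality, or of convergence of renormalization for the Harper operator. In this paper we prove both, for all $\alpha$ of {\it bounded type}, that is, with bounded continued fraction coefficients.

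To measure transport at a given energy, let $G_x(n;z)=\langle\delta_n,(H(x)-z)^{-1}\delta_0\rangle$. Parseval's identity
$$
\frac2T\int_0^\infty e^{-2t/T}|\langle\delta_n,e^{-itH(x)}\delta_0\rangle|^2\,dt=\frac1{\pi T}\int_\R|G_x(n;E+i/T)|^2\,dE
$$
decomposes the wave packet at time scale $T$ according to energy. The distance travelled by the component with energy $E$ is
$$
X_q(x,E,T)=\left(\frac{\sum_n|n|^q|G_x(n;E+i/T)|^2}{\sum_n|G_x(n;E+i/T)|^2}\right)^{1/q},\quad q>0.
$$
We write $f\lesssim g$ for $f\le Cg$, and $f\asymp g$ for $f\lesssim g\lesssim f$. Our main result is Theorem \ref{main}, which concerns general cocycles and is stated in Section 2. For the operators \eqref{h_def}, it has the following consequences.

\begin{cor}\label{cor_1}
Let $\alpha$ be of bounded type and $\mathfrak n\in\R/(\Z+\alpha\Z)$. There is a function $\ell=\ell_{\alpha,\mathfrak n}$, with $T^a\lesssim\ell(T)\lesssim T^b$ for some $0<a\le b<1$, such that the following holds. Let $v\in C^\omega(\T;\R)$ be arbitrary, and let $E$ be a critical energy of acceleration one with $\cN(E)\in\mathfrak n$. Then, for all $q>0$, all $x\in\T$ and all large $T$,
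\beq\label{scaling}
X_q(x,E,T)\asymp\frac1{L(E+i/T)}\asymp\frac1{\cN(E+1/T)-\cN(E-1/T)}\asymp\ell(T),
\eeq
with constants independent of $x$ and $T$.
\end{cor}

Every class $\mathfrak n$ occurs for the Harper operator, so this one operator determines all the functions $\ell_{\alpha,\mathfrak n}$.

\begin{cor}\label{cor_2}
Let $\alpha$ be a quadratic irrational and $\mathfrak n\subset\Q+\alpha\Q$. Then $\ell_{\alpha,\mathfrak n}(T)\asymp T^\kappa$ for some $\kappa=\kappa(\alpha,\mathfrak n)\in(0,1)$. Moreover, let $E_0\in\Sigma_\alpha$ be an energy of the Harper operator with $\cN(E_0)\in\mathfrak n$. Then there is $\Lambda>1$ such that the sets $\Lambda^j(\Sigma_\alpha-E_0)$ converge as $j\to\infty$, in the sense of Kuratowski, to a closed set $\Sigma_*\ne\{0\}$ with $\Lambda\Sigma_*=\Sigma_*$.
\end{cor}

Corollary \ref{cor_2} covers the center of the spectrum and all gap edges. At these points it confirms the self-similarity observed since Hofstadter \cite{Hof}. We do not treat higher acceleration or frequencies of unbounded type.

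The proof has three steps. First, a critical cocycle is uniformly hyperbolic on both sides of the real axis. This allows us to extend it to the Riemann sphere and conjugate it to a trigonometric polynomial of degree one. The idea comes from Birkhoff's theory of $q$-difference equations \cite{Bi}, and Buslaev and Fedotov \cite{BF} discovered that renormalization can be performed within such polynomials. Second, a critical cocycle preserves a positive matrix-valued measure. Pairing with this measure detects the expanding direction of renormalization, and its Cauchy transform produces the contracting one. Third, we follow the stable curves until they reach the Harper family.

\section{Preliminaries and the main result}
\subsection{Critical cocycles}
For $A\in C^\omega(\T;\SL(2,\R))$, define $A_0=I$ and $A_{n+1}(x)=A(x+n\alpha)A_n(x)$, $n\in\Z$. By unique ergodicity \cite{Fu}, the Lyapunov exponent on the line $\im x=\eps$ is
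$$
L(\alpha,A,\eps)=\lim_{n\to\infty}\frac1n\log\sup_{x\in\T}\|A_n(x+i\eps)\|.
$$
We use the following result of Avila \cite[Theorems 5 and 6]{Av}.

\begin{prop}\label{prop_Av}
The function $\eps\mapsto L(\alpha,A,\eps)$ is even, convex and piecewise affine, with slopes in $2\pi\Z$. The cocycle $A(\cdot+i\eps)$ is uniformly hyperbolic if and only if this function is positive and affine near $\eps$.
\end{prop}

Let $\Crit_\alpha$ be the set of null-homotopic $A$ with $L(\alpha,A,\eps)=2\pi|\eps|$ for small $\eps$. We call $A$ and $\wt A$ {\it equivalent} if
$$
\wt A(x+\varphi)=\pm B(x+\alpha)^{-1}A(x)B(x)
$$
for some $\varphi\in\R$ and some analytic $B\colon\R\to\SL(2,\R)$ with $B(x+1)=\pm B(x)$.

Let $\varrho(A)\in\R/\Z$ be the fibered rotation number of the action on $\R\mathbb P^1$, so that $\varrho(S_E)=-\cN(E)$. An equivalence changes $\varrho$ by $\alpha$ times the degree of $B$ as a loop in $\mathrm{PSL}(2,\R)$. We measure the growth of a cocycle by
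\beq\label{w_def}
w_n(A,x)=\Big(\det\sum_{0\le j<n}A_j(x)^TA_j(x)\Big)^{1/2}=\Big(\frac12\sum_{0\le j,k<n}\|A_{k-j}(x+j\alpha)\|^2\Big)^{1/2}.
\eeq
Matrix norms are Hilbert--Schmidt norms. Up to a shift of $x$, an equivalence changes $w_n$ by a bounded factor.

\subsection{The model family}
Consider the smooth connected surface
$$
M=\{p=(s,e,r)\in\R^3\colon r^2+s^2e^2=1+s^2\}.
$$
With $\sigma=\sqrt{1+s^2}$, let
\beq\label{model}
A_p(x)=\begin{pmatrix}(\sigma+1)(e-\cos2\pi x)&s\sin2\pi x-r\\ s\sin2\pi x+r&(\sigma-1)(e+\cos2\pi x)\end{pmatrix}\in\SL(2,\R).
\eeq
For $p=(0,E/2,1)$ this is the Harper cocycle at energy $E$. In particular, all $A_p$ are null-homotopic. We call $p$ {\it critical} if $A_p\in\Crit_\alpha$.

The family has two symmetries. The first is $\iota(s,e,r)=(s,-e,-r)$, for which $A_{\iota p}(x)=-A_p(x+\frac12)$. For the second, let $s\ne0$ and $\epsilon=\sgn s$, and define $\vartheta$ by $|s|e+ir=\sigma e^{i\vartheta}$. Let $R_\vartheta$ be the rotation by the angle $\vartheta$, and $D_t=\diag(\sqrt{1+t^2}+t,\sqrt{1+t^2}-t)$. Multiplying out, we find
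$$
D_{1/|s|}^{1/2}A_p(x)D_{1/|s|}^{-1/2}=F_1(x)F_2(x),\quad F_1=D_{1/|s|}R_{\vartheta/2-\epsilon\pi x},\quad F_2=D_{|s|}^{-1}R_{\vartheta/2+\epsilon\pi x}.
$$
This cocycle is conjugate to $R_{\pi/2}F_2(x+\alpha)F_1(x)R_{-\pi/2}$. The latter has the same form in the variable $x+\alpha/2$, with parameters
$$
\tau(s,\vartheta)=(-1/s,\ \vartheta+\epsilon\pi\alpha).
$$
Thus $A_p$ and $A_{\tau p}$ are equivalent. The conjugacy is antiperiodic and changes $\varrho$ by $\pm\alpha$, with opposite signs for $s>0$ and $s<0$. The maps $\iota$ and $\tau$ are commuting involutions. The quotient $\mathcal M_\alpha=M/\langle\iota,\tau\rangle$ is the surface obtained from $\{|s|\le1\}/\iota$ by gluing its two boundary circles.

\subsection{Renormalization}
We use renormalization in the form of monodromization \cite{BF}. By \cite[Lemma 4.1]{AK}, the equation
\beq\label{psi}
\Psi(x+\alpha)=\pm A(x)\Psi(x)
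\eeq
has an analytic solution $\Psi\colon\R\to\SL(2,\R)$. The equation extends $\Psi$ to a strip, in which it grows at most exponentially. The function
\beq\label{mono}
A'(y)=\Psi(\alpha y+1)^{-1}\Psi(\alpha y)
\eeq
is $1$-periodic, and we consider it as a cocycle over the rotation by $\alpha'=\{1/\alpha\}$. Two solutions of \eqref{psi} differ by a right factor which is $\alpha$-periodic up to sign. It follows that the class $\cR A$ of $A'$ depends only on the class of $A$.

The iterates are $A'_n(y)=\Psi(\alpha y+n)^{-1}\Psi(\alpha y)$. Up to bounded factors, they are inverses of iterates of $A$ of order $n/\alpha+O(1)$. If $A$ is null-homotopic, a lift of $\Psi$ to the universal cover of $\SL(2,\R)$ gives periodic lifts of both $\pm A$ and $A'$. In particular, $A'$ is null-homotopic. Writing $\wt\varrho\in\R$ for the rotation numbers of these lifts, we get
\beq\label{Lrho}
L(\alpha',A',\eps)=\alpha^{-1}L(\alpha,A,\alpha\eps),\qquad\wt\varrho(A')=-\alpha^{-1}\wt\varrho(A).
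\eeq
So $\cR$ sends classes in $\Crit_\alpha$ to classes in $\Crit_{\alpha'}$. We put
$$
\alpha_0=\alpha,\quad\alpha_{k+1}=\{1/\alpha_k\},\quad\beta_0=1,\quad\beta_k=\alpha_0\cdots\alpha_{k-1}.
$$

\subsection{Main result}
\begin{defi}
We say that $A,\wt A\in\Crit_\alpha$ are {\it asymptotic} if there are bounded sequences $p_k,\wt p_k\in M$ with $A_{p_k}\in\cR^kA$, $A_{\wt p_k}\in\cR^k\wt A$, and $|p_k-\wt p_k|\le C\theta^k$ for some $\theta<1$.
\end{defi}

\begin{theorem}\label{main}
Let $\alpha$ be of bounded type and $A\in\Crit_\alpha$.
\begin{enumerate}
\item[(i)] $A$ is equivalent to $A_p$ for some $p\in M$, which is unique up to $\iota$ and $\tau$. This identifies the classes in $\Crit_\alpha$ with a compact subset of $\mathcal M_\alpha$.
\item[(ii)] Near each point of this set, $\cR$ is the restriction of an analytic local diffeomorphism. Along the orbit $\cR^kA$, the derivatives of these maps are uniformly hyperbolic, with one expanding and one contracting direction.
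\item[(iii)] For every $\varrho_0\in\varrho(A)+\alpha\Z$, the cocycle $A$ is asymptotic to the Harper cocycle at an energy $E_0\in\Sigma_\alpha$ with rotation number $\varrho_0$.
\item[(iv)] If $\wt A\in\Crit_\alpha$ and $\varrho(\wt A)\in\varrho(A)+\alpha\Z$, then $w_n(A,x)\asymp w_n(\wt A,\wt x)$ uniformly in $n,x,\wt x$. Moreover, there are $1<\gamma_1\le\gamma_2$ such that
\beq\label{regular}
K^{\gamma_1}\lesssim w_{Kn}(A,x)/w_n(A,x)\lesssim K^{\gamma_2},\quad K,n\in\mathbb N.
\eeq
\end{enumerate}
\end{theorem}

\section{Proof of Theorem \ref{main}}
Fix a bound on the continued fraction coefficients, and let $\cA\subset(0,1)$ be the compact set of irrationals that satisfy it. It is invariant under $\alpha\mapsto\{1/\alpha\}$. All frequencies below belong to $\cA$.

Let $J=R_{\pi/2}$ and $\Ad g\,X=gXg^{-1}$. The cone
$$
\cC=\{JQ\colon Q=Q^T\ge0\}\subset\mathfrak{sl}(2,\R)
$$
is $\Ad$-invariant, since $\Ad g^{-1}(JQ)=Jg^TQg$. Put $\langle X,Y\rangle=-\tr XY$, and $|X|=\langle J,X\rangle=\tr Q$ for $X=JQ\in\cC$. For $X,Y\in\cC$ we have $\langle X,Y\rangle\ge0$ and Minkowski's inequality
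\beq\label{mink}
\sqrt{\det(X+Y)}\ge\sqrt{\det X}+\sqrt{\det Y},
\eeq
which is strict unless $X\wedge Y=0$.

\subsection{The normal form}
\begin{lemma}\label{irred}
A cocycle $A\in\Crit_\alpha$ is not equivalent to a triangular or an $\mathrm{SO}(2)$-valued cocycle. If $\Gamma\colon\R\to\cC$ is analytic and
$$
\Gamma(x+1)\wedge\Gamma(x)=\Gamma(x+\alpha)\wedge\Ad A(x)\Gamma(x)=0
$$
for all $x$, then $\Gamma\equiv0$.
\end{lemma}
\begin{proof}
In both cases the cocycle would be triangular over $\C$, with diagonal entries of winding number zero. For rotations, this uses that $A$ is null-homotopic. Then $L(\alpha,A,\eps)$ would be constant near $\eps=0$.

If $\Gamma\not\equiv0$, its projective class extends through the zeros of $\Gamma$ to an invariant analytic map from $\T$ to the closed disc $\mathbb P\cC$. By minimality, it takes values only in the interior or only in the boundary. These are the two cases just excluded.
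\end{proof}

Let $\cP$ be the set of loops of the form
$$
A(x)=U-(I+P)\cos2\pi x+Q\sin2\pi x,\qquad U\in\R^{2\times2},\quad P,Q\in\mathfrak{sl}(2,\R),
$$
with $\det A\equiv1$.

\begin{lemma}\label{slice}
Every null-homotopic $A\in\cP$ equals $g^{-1}A_pg$ for some $p\in M$ and $g\in\SL(2,\R)$, and $p$ is unique. Near $A_p$, the equations defining $\cP$ have independent differentials, and $(p,g)$ are analytic local coordinates on $\cP$.
\end{lemma}
\begin{proof}
The determinant is a quadratic form of signature $(2,2)$ on $\R^{2\times2}$. The condition $\det A\equiv1$ consists of five equations: $U$, $I+P$, $Q$ are pairwise orthogonal, $1+\det P=\det Q$, and $\det U+\det Q=1$.

Suppose that $\det Q>0$. Then $I+P$ and $Q$ span a positive plane. The orthogonal projection of $\SL(2,\R)$ to this plane misses the origin, and the projection of $A$ winds once around it. So $A$ is not null-homotopic.

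Hence $\det Q\le0$, and after a constant conjugation $P=\diag(\sigma,-\sigma)$ with $\sigma\ge1$. The equations become
$$
Q=\begin{pmatrix}0&s_1\\s_2&0\end{pmatrix},\quad U=\begin{pmatrix}(\sigma+1)e&-r_1\\r_2&(\sigma-1)e\end{pmatrix},
$$
$$
\sigma^2=1+s_1s_2,\qquad r_1s_2=r_2s_1,\qquad r_1r_2+s_1s_2e^2=1+s_1s_2.
$$
Either $s_1s_2>0$, or $s_1s_2=0$ and $r_1r_2=1$. The remaining diagonal conjugations multiply $(s_1,r_1)$ by a number $t>0$ and $(s_2,r_2)$ by $t^{-1}$. Exactly one of them makes the entries of a pair with positive product equal. The middle equation then makes the entries of the other pair equal, and we obtain \eqref{model}.

Near $A_p$, both normalizing conjugations depend analytically on $(U,P,Q)$. After them, four of the equations solve for $Q_{11}$, $U_{22}$, $\sigma$, and one of $r_1-r_2$, $s_1-s_2$. The fifth is the equation of the smooth surface $M$. This proves the second claim.
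\end{proof}

Let $\zeta=e^{2\pi ix}$ and $\Delta(x)=\diag(\zeta^{-1},\zeta)$. A {\it diagonal frame} for $A$ is a holomorphic $1$-periodic map $\Pi$, from a horizontal strip in the upper half-plane to $\SL(2,\C)$, such that
$$
\Pi(x+\alpha)^{-1}A(x)\Pi(x)=\Delta(x+\varphi)
$$
for some $\varphi\in\R$, called its {\it phase}. The columns of $\Pi$ span the unstable and stable directions. So two diagonal frames differ by a factor $\diag(u,u^{-1})$ with $u(x+\alpha)/u(x)$ constant. By Fourier expansion, $u=u_0\zeta^n$ with $n\in\Z$. If one of the frames is antiperiodic instead, then $n\in\Z+\frac12$.

\begin{lemma}\label{frames}
A point $p\in M$ is critical if and only if $L(\alpha,A_p,0)=0$. The critical pairs $(\alpha,p)$ form a closed subset of $\cA\times M$, and those with $|s|\le2$ form a compact set.

Let $(\alpha_*,p_*)$ be critical and $\eps>0$. For $(\alpha,\lambda)\in\cA\times M$ near $(\alpha_*,p_*)$, the cocycle $A_\lambda$ has a diagonal frame $\Pi_\lambda$ of phase $\frac12$ which is holomorphic in the disc $|\zeta|<e^{-2\pi\eps}$. It is continuous in $\alpha$ and holomorphic in $\lambda$ in a complex neighborhood of $p_*$.
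\end{lemma}
\begin{proof}
The matrix $\zeta A_p$ is a polynomial in $\zeta$, with eigenvalues $-1$ and $0$ at $\zeta=0$. So it has a holomorphic dominated splitting near $\zeta=0$, and $L(\alpha,A_p,\eps)=2\pi\eps$ for large $\eps$. Proposition \ref{prop_Av} gives
$$
L(\alpha,A_p,\eps)=\max\{L(\alpha,A_p,0),2\pi|\eps|\}.
$$
Thus $A_p$ is either critical or uniformly hyperbolic. The latter condition is open. For $|s|\le2$ and large $|e|$ it holds by the cone criterion, since $A_p=e\diag(\sigma+1,\sigma-1)+O(1)$.

At a critical pair, the splitting is dominated on every circle $|\zeta|=\mathrm{const}<1$, and hence on each closed subdisc. A dominated splitting persists under perturbation, and is holomorphic in $(\zeta,\lambda)$ and continuous in $\alpha$. Trivialize the two line bundles on the disc. The multiplier of the unstable one is $-\zeta^{-1}e^{g(\zeta)}$ with $g(0)=0$. Since $\alpha\in\cA$, the equation $g(\zeta)=g_1(e^{2\pi i\alpha}\zeta)-g_1(\zeta)$ is solved by a convergent power series. Rescaling the columns by $e^{\pm g_1}$ removes $g$.
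\end{proof}

\begin{proof}[Proof of Theorem \ref{main}(i)]
{\it Existence.} By Proposition \ref{prop_Av}, $A$ is uniformly hyperbolic in a strip $0<\im x<h$. Holomorphic line bundles on an annulus are trivial. Since $L(\alpha,A,\eps)=2\pi\eps$, the unstable multiplier is $c\zeta^{-1}e^{g}$, where $|c|=1$ and $g$ has zero mean. Removing $g$ as above gives a diagonal frame $\Pi$ on this strip.

Cover the $\zeta$-sphere by the annulus $|\im x|<h$ and the discs $|\zeta|<1$ and $|\zeta|>1$. The transition functions $\Pi(x)$ and $\overline{\Pi(\bar x)}$ define a rank two vector bundle with trivial determinant. It has a real structure over $x\mapsto\bar x$, so it is a bundle on the real projective line. By the Birkhoff--Grothendieck theorem, valid over any field \cite{HM}, it splits over $\R$ as $\mathcal O(k)\oplus\mathcal O(-k)$ with $k\ge0$.

In terms of matrices, there is an analytic $B\colon\R\to\SL(2,\R)$ with $B(x+1)=(-1)^kB(x)$ such that $\Pi^{-1}B\diag(\zeta^{-k/2},\zeta^{k/2})$ extends holomorphically to $|\zeta|<1$. Hence $\widehat A=B(\cdot+\alpha)^{-1}AB$ extends to the upper half-plane, and by reflection to $\C$. As $\zeta\to0$,
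$$
\widehat A_{11},\widehat A_{22}=O(\zeta^{-1}),\qquad\widehat A_{21}=O(\zeta^{k-1}),\qquad\widehat A_{12}=O(\zeta^{-k-1}).
$$
Lemma \ref{irred} gives $\widehat A_{21}\not\equiv0$, so $k\le1$. If $k=0$, then $\widehat A$ is a trigonometric polynomial of degree at most one. If $k=1$, then $\widehat A_{21}=c$ is a nonzero constant. Conjugation by $\left(\begin{smallmatrix}1&-\widehat A_{22}/c\\0&1\end{smallmatrix}\right)$ then turns $\widehat A$ into
$$
\begin{pmatrix}\widehat A_{11}(x)+\widehat A_{22}(x+\alpha)&-1/c\\c&0\end{pmatrix},
$$
which again has degree at most one.

For such a polynomial, the slopes of $L(\alpha,\widehat A,\cdot)$ are at most $2\pi$. By convexity, $L(\alpha,\widehat A,\eps)=2\pi\eps$ for all $\eps>0$. The coefficient of $\zeta^{-1}$ has zero determinant, and letting $\eps\to\infty$ shows that its trace has modulus one. After a translation, $\widehat A\in\cP$, and Lemma \ref{slice} applies. Using $\tau$, we can make $|s|\le1$. Compactness follows from Lemma \ref{frames}.

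{\it Uniqueness.} Using $\iota$ to remove the sign, suppose that $A_{p'}(x+\varphi)=B(x+\alpha)^{-1}A_p(x)B(x)$. Comparing diagonal frames, we get
$$
B(x)=\Pi_p(x)\diag(u_0\zeta^n,u_0^{-1}\zeta^{-n})\Pi_{p'}(x+\varphi)^{-1},\qquad n\in\tfrac12\Z,\quad\varphi\equiv n\alpha\bmod1.
$$
Replacing $B(x)$ by $B(x)A_{p'}(x+\varphi)^{-1}$ replaces $(n,\varphi)$ by $(n+1,\varphi+\alpha)$. So we may assume that $n\in\{0,\frac12\}$.

If $n=0$, then $B$ is bounded and entire, hence constant, and $p'=p$ by Lemma \ref{slice}. If $n=\frac12$ and $s(p)\ne0$, replacing $p$ by $\tau p$ reduces to the case of integer $n$. Finally, let $n=\frac12$ and $s(p)=0$. Then $B=B_1e^{-\pi ix}+\overline{B_1}e^{\pi ix}$. The range of $B_1$ is the stable direction of $A_p$ at $\zeta=0$, which is spanned by the real vector $(0,1)^T$. This gives $\det B=0$, a contradiction.
\end{proof}

Since $\iota$ and $\tau$ are locally Lipschitz, part (i) shows that being asymptotic is an equivalence relation.

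\subsection{Renormalization as a map of the surface}
A {\it step} at a critical pair $(\alpha,p)$ consists of an analytic map $f$ from the $\delta$-neighborhood of $p$ in $M$ to $M$, a number $\varphi\in\R$, and an analytic family $\Psi_\lambda\colon\R\to\SL(2,\R)$ with
\beq\label{step}
\Psi_\lambda(x+\alpha)=\pm A_\lambda(x)\Psi_\lambda(x),\qquad\Psi_\lambda(x+1)^{-1}\Psi_\lambda(x)=\pm A_{f(\lambda)}(x/\alpha+\varphi).
\eeq
It will matter that $\varphi$ does not depend on $\lambda$. The step {\it has constants} $(\delta,h,C)$ if $\|f\|_{C^2}\le C$, and $\Psi_\lambda$ is holomorphic and bounded by $C$ for $|\re x|\le2$, $|\im x|\le h$. A step followed by $\iota$ or $\tau$ is again a step, possibly with other constants.

\begin{lemma}\label{steps}
There are constants $(\delta,h,C)$, depending only on $\cA$, such that every critical pair $(\alpha,p)$ with $|s(p)|\le2$ has a step with these constants and $|s(f(p))|\le2$.
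\end{lemma}
\begin{proof}
By compactness, it suffices to treat $(\alpha,\lambda)$ near a fixed critical pair $(\alpha_*,p_*)$. By part (i), we can choose a solution $\Psi_*$ of \eqref{psi} for which \eqref{mono} equals $\pm A_{p'}(\cdot+\varphi_*)$ with $|s(p')|\le1$. We absorb the sign in \eqref{psi} into $A_\lambda$. The series
$$
\sum_{j\in\Z}e^{-(y+j)^2}(A_\lambda)_j(\alpha y)^{-1}\Psi_*(\alpha_*(y+j))
$$
converges in a strip and solves \eqref{psi} in the variable $x=\alpha y$. At $(\alpha_*,p_*)$ and for real $y$, it is a positive multiple of $\Psi_*$. Its determinant is periodic in $y$. Dividing by the square root of the determinant, we get solutions $\Psi_\lambda$ in a fixed strip $|\im y|<2h$. Let $A'_\lambda$ be the corresponding cocycles \eqref{mono}.

Choose $g(x)=\exp(-\pi ix^2/\alpha+icx)$, with $c$ real and continuous in $\alpha$, so that $\Pi_\lambda\diag(g,g^{-1})$ also solves \eqref{psi}. Then $(\Psi_\lambda^{-1}\Pi_\lambda\diag(g,g^{-1}))(\alpha y)$ is $1$-periodic near the line $\im y=h$. It conjugates $A'_\lambda$ to the diagonal matrix with first entry $g(\alpha y)/g(\alpha y+1)$, which is $e^{2\pi iy}$ times a unimodular constant. Multiplying on the right by $J$, we get a diagonal frame $\Pi'_\lambda$ for $A'_\lambda$ whose phase depends only on $\alpha$. After multiplication by a fixed factor $\diag(u,u^{-1})$, $u=u_0e^{2\pi iny}$, its value at $(\alpha_*,p_*)$ is $\Pi'_*=\Pi_{p'}(\cdot+\varphi_*)$. This matrix is holomorphic and bounded for $\im y\ge h$.

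On the line $\im y=h$, we factorize
$$
\Pi'_\lambda(\Pi'_*)^{-1}=e^{b}e^{b_+}.
$$
Here $b$ and $b_+$ are periodic and traceless, $b$ is holomorphic in $|\im y|<h$, real on $\R$ and of zero mean, and $b_+$ has only nonnegative Fourier modes. In the Wiener algebra of the line, the linearization $(b,b_+)\mapsto b+b_+$ is an isomorphism of real Banach spaces, because the negative modes determine $b$. By the inverse function theorem, the factorization exists and is analytic in $\lambda$, with bounds uniform in $\alpha$.

The conjugate of $A'_\lambda$ by $e^b$ has the diagonal frame $e^{b_+}\Pi'_*$, which is holomorphic and bounded for $\im y>h$. So this conjugate extends to the upper half-plane, with a simple pole at $e^{2\pi iy}=0$. By reflection, it is a trigonometric polynomial of degree one. The trace of its leading coefficient is determined by the phase of the frame. Hence, up to a sign and a translation depending only on $\alpha$, it lies in $\cP$ near $A_{p'}$. Lemma \ref{slice} provides $f(\lambda)$ and a constant conjugation $g_\lambda$. It remains to replace $\Psi_\lambda(x)$ by $\Psi_\lambda(x)e^{b(x/\alpha)}g_\lambda$ and to decrease $h$.
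\end{proof}

A {\it chain} is a sequence of steps $f_k$ at critical pairs $(\alpha_k,p_k)$, $k\ge0$, with common constants, $|p_0|\le C$ and $p_{k+1}=f_k(p_k)$. By Lemma \ref{steps}, each critical $p_0$ with $|s|\le2$ starts a chain whose constants depend only on $\cA$. In the next two subsections, all estimates depend only on $\cA$ and on the constants of the chain.

\subsection{Growth of transfer matrices}
Fix a chain. Let $A=A_{p_0}$, and let $\Psi_k$ be the solution in the $k$th step at $\lambda=p_k$. Iterating \eqref{step}, we find $\varphi_k\in[0,1)$, with $\varphi_0=0$, such that
$$
\Phi_k(x)=\Psi_0(x/\beta_0+\varphi_0)\cdots\Psi_{k-1}(x/\beta_{k-1}+\varphi_{k-1}),\qquad A^{(k)}=A_{p_k}(\cdot+\varphi_k)
$$
satisfy
\beq\label{action}
A_t(x)\Phi_k(x)=\pm\Phi_k(x+\gamma)A^{(k)}_{t'}(x/\beta_k),\qquad\gamma=m+t\alpha=\beta_k(m'+t'\alpha_k).
\eeq
Here $\gamma$ runs over the group $\Z+\alpha\Z=\beta_k(\Z+\alpha_k\Z)$. By the theory of continued fractions, $\beta_k\equiv t_k\alpha\bmod1$ with $|t_k|\le\beta_k^{-1}$. The two sets of coordinates are related by
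\beq\label{coords}
t=m't_k+t't_{k+1},\qquad|t'|=|\gamma t_k-t\beta_k|.
\eeq
Since $\alpha\in\cA$, there is a nondecreasing sequence $n_k\asymp\beta_k^{-1}$ such that any $n_k$ consecutive points of an orbit of the rotation meet $[0,\beta_k)$. For $0\le\eps\le h$, put
$$
N_k(\eps)=\max\Big\{\sum_{|j|\le n_k}\|(A_j\Phi_k)(\beta_ky)\|^2\colon0\le\re y\le1,\ |\im y|\le\eps\Big\},\qquad N_k=N_k(0).
$$
For an interval $I\subset\Z$, let
$$
X_k(I,x)=\sum_{j\in I}\Ad(A_j(x)\Phi_k(x))^{-1}J.
$$

\begin{prop}\label{growth}
We have $N_{k+1}\asymp N_k$, and $w_n(A,x)\asymp N_k$ for all $x\in\T$ and $n\asymp\beta_k^{-1}$. There are $K_0$ and $\theta<1$ such that, for $x\in[0,\beta_k]$, both eigenvalues of $J^{-1}X_k([-K_0n_k,K_0n_k],x)$ are $\asymp N_k$, and
\beq\label{gain}
\beta_{k+j}N_{k+j}\gtrsim\theta^{-j}\beta_kN_k,\quad j,k\ge0.
\eeq
\end{prop}
\begin{proof}
{\it Step 1: complex bounds.} For every $K$,
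\beq\label{cover}
\sum_{|j|\le Kn_k}\|(A_j\Phi_k)(\beta_ky)\|^2\le C_KN_k(\eps),\qquad|\re y|\le K,\quad|\im y|\le\eps.
\eeq
Indeed, let $x=\beta_ky$. Cover the range of $j$ by $O(K)$ intervals $|j-t|\le n_k$, where $\re x+\gamma\in[0,\beta_k)$ for some $\gamma=m+t\alpha$. By \eqref{action},
$$
(A_j\Phi_k)(x)=\pm(A_{j-t}\Phi_k)(x+\gamma)A^{(k)}_{t'}(y),
$$
and $|t'|\lesssim K$ by \eqref{coords}. This proves \eqref{cover}.

Since $\Psi_k^{\pm1}$ are bounded, \eqref{cover} gives $N_{k+1}\asymp N_k$ and $N_{k+1}(h)\lesssim N_k(\alpha_kh)$. The logarithm of the sum defining $N_k(\eps)$ is subharmonic in $y$. Apply the two constants theorem in the rectangle $[-1,2]+i[0,h]$, using \eqref{cover} on its boundary. Since $\max\cA<1$, we get
$$
N_k(\alpha_kh)\lesssim N_k^{\omega}N_k(h)^{1-\omega}
$$
for a fixed $\omega>0$. So $d_k=\log(N_k(h)/N_k)$ satisfies $d_{k+1}\le(1-\omega)d_k+C$, and is bounded. Consequently, the holomorphic functions
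$$
\Gamma_k(y)=N_k^{-1}X_k([-n_k,n_k],\beta_ky)
$$
are locally uniformly bounded in $|\im y|<h$. They are $\cC$-valued on $\R$, and $\max_{[0,1]}|\Gamma_k|=1$.

{\it Step 2: two independent directions.} We claim that there are $K,c>0$ with the following property. For all $k$ and $x\in[0,\beta_k]$, there are intervals $I_1,I_2\subset[-Kn_k,Kn_k]$ with
\beq\label{indep}
\|X_k(I_1,x)\wedge X_k(I_2,x)\|\ge cN_k^2.
\eeq
By \eqref{action},
$$
N_k^{-1}X_k([t-n_k,t+n_k],\beta_ky)=\Ad A^{(k)}_{t'}(y)^{-1}\,\Gamma_k(y+m'+t'\alpha_k),
$$
where $|t|\lesssim(|m'|+|t'|)n_k$ by \eqref{coords}. Suppose that the claim fails, and take counterexamples with $K\to\infty$ and $c\to0$, possibly from different chains with the same constants. Along a subsequence, $(\alpha_k,A^{(k)},\Gamma_k,y)$ converges to some $(\alpha',A',\Gamma,y_0)$ with $A'\in\Crit_{\alpha'}$ and $\Gamma\not\equiv0$. Any two of the vectors $\Ad A'_{t'}(y_0)^{-1}\Gamma(y_0+m'+t'\alpha')$ are linearly dependent. So the identities of Lemma \ref{irred} hold on the dense set $y_0+\Z+\alpha'\Z$, and hence everywhere. This contradicts that lemma.

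For real $x$, let $W_x(I)=\sqrt{\det X_k(I,x)}$. This quantity does not depend on $k$, is superadditive in $I$ by \eqref{mink}, and equals $W_{x+t\alpha}(I-t)$. Put $K_0=K+2$. For $x\in[0,\beta_k]$ and $I\supset[-K_0n_k,K_0n_k]$ with $|I|\lesssim n_k$, the estimates \eqref{cover}, \eqref{indep} and the strict form of \eqref{mink} give
$$
|X_k(I,x)|\lesssim N_k,\qquad W_x(I)\gtrsim N_k.
$$
This proves the statement about eigenvalues. Any pair $(x,I)$ with $|I|\ge m_k:=(2K_0+4)n_k$ and $|I|\lesssim n_k$ can be shifted into this position. Since $N_{k+1}\asymp N_k$, we obtain $w_n(A,x)\asymp N_k$ for $n\asymp n_k$.

{\it Step 3: superlinear growth.} Let
$$
g_k=\inf\{W_x(I)/|I|\colon x\in\T,\ |I|\ge n_k\}.
$$
By superadditivity, it suffices to consider $|I|\le2n_k$, so $g_k\asymp\beta_kN_k$.

Take $(x,I)$ with $m_k\le|I|\le2m_k$, shifted as above. Each of $X_k(I_1,x)$, $X_k(I_2,x)$ is a difference of two sums over initial segments of $I$. By \eqref{indep} and \eqref{cover}, these four sums cannot all be nearly proportional to $X_k(I,x)$. Hence $I$ splits into two intervals $I'$, $I''$, each of length at least $n_k$, with
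$$
\|X_k(I',x)\wedge X_k(I'',x)\|\gtrsim N_k^2.
$$
The strict form of \eqref{mink} and compactness give
$$
W_x(I)\ge W_x(I')+W_x(I'')+c'N_k\ge(1+c'')g_k|I|.
$$
By superadditivity, the resulting bound holds for all $|I|\ge m_k$. So $g_{k+j_0}\ge(1+c'')g_k$ for a fixed $j_0$, which implies \eqref{gain}.
\end{proof}

\subsection{Hyperbolicity}
Let $p$ be critical and $A=A_p$. A finite $\cC$-valued measure $\mu$ on $\T$ is {\it invariant} if
$$
d\mu(x+\alpha)=\Ad A(x)\,d\mu(x).
$$
We also view $\mu$ as a periodic measure on $\R$, and write $|\mu|=|\mu(\T)|$. For $Y\in T_pM$ and a matrix function $b$, put
$$
a_Y=A^{-1}\partial_YA_p,\qquad\mu[Y]=\int_\T\langle a_Y,d\mu\rangle,\qquad(\mathsf db)(x)=b(x)-\Ad A(x)^{-1}b(x+\alpha).
$$
We say that a periodic function $b$, defined for small $\im x\ne0$, {\it has jump} $\mu$ if it differs from
$$
b_\mu(x)=\int_\T\pi\cot\pi(x-y)\,d\mu(y)
$$
by an element of $C^\omega(\T;\mathfrak{sl}(2,\R))$. Finally, let $Z=r\partial_e-s^2e\,\partial_r$. This vector field on $M$ has no zeros and spans $\ker ds$.

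\begin{lemma}\label{measures}
Let $p$ be critical.
\begin{enumerate}
\item[(a)] $A_p$ has a nonzero invariant measure.
\item[(b)] For each invariant $\mu$, there is a unique $\xi(\mu)\in T_pM$ such that $a_{\xi(\mu)}=\mathsf db$ for some $b$ with jump $\mu$.
\item[(c)] $|\mu[Z]|\asymp\|\xi(\mu)\|\asymp|\mu|$, uniformly on compact sets of critical pairs.
\item[(d)] Given a step at $p$, let $\mu'$ be the image of $\Ad\Psi_p(x)^{-1}d\mu(x)$ under $x\mapsto x/\alpha+\varphi$. Then $\mu'$ is an invariant measure of $A_{f(p)}$, and
$$
\mu'[Df\,Y]=-\mu[Y],\qquad Df\,\xi(\mu)=\alpha^{-1}\xi(\mu').
$$
\end{enumerate}
\end{lemma}
\begin{proof}
(a) Apply the Schauder--Tychonoff theorem to the normalized action of the cocycle on the weak-$*$ compact convex set $\{|\mu|=1\}$. It gives an eigenmeasure with an eigenvalue $t>0$. Since $t^{\pm n}\le\sup\|A_n\|^2=e^{o(n)}$, we have $t=1$.

(b) By invariance,
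$$
A(x)\,\mathsf db_\mu(x)=\int_\T\pi\cot\pi(x-y)\,\big[A(x)\,d\mu(y)-A(y)\,d\mu(y)\,A(y)^{-1}A(x)\big].
$$
The bracket vanishes at $x=y$, so this is a real trigonometric polynomial of degree at most one. Its coefficients at $\zeta^{\pm1}$ are commutators, hence traceless. Also $\tr\mathsf db_\mu=0$. By Lemma \ref{slice}, this polynomial is tangent to $\cP$, and
$$
\mathsf db_\mu=a_\xi+\mathsf dX
$$
for a unique $\xi\in T_pM$ and a unique constant $X\in\mathfrak{sl}(2,\R)$. The vector $\xi$ is linear in $\mu$ and continuous in $(\alpha,p,\mu)$, with the weak-$*$ topology on measures.

For uniqueness, suppose that $a_Y=\mathsf db$ with $b\in C^\omega(\T;\mathfrak{sl}(2,\R))$. The phase of $\Pi_\lambda$ does not depend on $\lambda$, so differentiation gives
\beq\label{exact}
a_Y=-\mathsf dc_Y,\qquad c_Y=(\partial_Y\Pi_p)\Pi_p^{-1},\quad\im x>\eps.
\eeq
Thus $\mathsf d(b+c_Y)=0$ in a strip. In the frame $\Pi_p$, the off-diagonal entries of $b+c_Y$ vanish by hyperbolicity, and the diagonal ones are constant. So $b$ extends to a bounded function on the upper half-plane, and by reflection it is constant. Lemma \ref{slice} gives $Y=0$.

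(c) By compactness, it suffices to show that $\mu[Z]\ne0$ and $\xi(\mu)\ne0$ when $\mu\ne0$. A computation gives $\det a_Z=s^2\sigma^2$. If $s\ne0$, one of $\pm a_Z$ takes values in the interior of $\cC$, so $\mu[Z]\ne0$. If $s=0$, then $a_Z=-2J\diag(1,0)$. In this case $\mu[Z]=0$ would force $\mu$ to take values in $\R a_Z$. This contradicts invariance, since $\Ad A(x)a_Z\wedge a_Z\ne0$ for all $x$.

If $\xi(\mu)=0$, then $\mathsf db=0$ for some $b$ with jump $\mu$. By \eqref{exact} and a shift of the variable by $\alpha$, the integral of $\langle a_Z,b\rangle$ over a horizontal circle above the real axis vanishes. By reflection, so does the integral over a circle below it. The difference of these integrals is $\pm2\pi i\,\mu[Z]\ne0$, a contradiction.

(d) Periodicity and invariance of $\mu'$ follow from \eqref{step}. Let $\psi=(\partial_Y\Psi_p)\Psi_p^{-1}$. Differentiating \eqref{step}, we get
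\beq\label{diff}
\mathsf d\psi=-a_Y,\qquad a_{Df\,Y}(x/\alpha+\varphi)=\Ad\Psi_p(x)^{-1}\big(\psi(x)-\psi(x+1)\big).
\eeq
Therefore
$$
\mu'[Df\,Y]=\Big(\int_{[0,\alpha)}-\int_{[1,1+\alpha)}\Big)\langle\psi,d\mu\rangle=\int_{[0,1)}\langle\mathsf d\psi,d\mu\rangle=-\mu[Y].
$$
Now let $Y=\xi(\mu)$ and $a_Y=\mathsf db$, where $b$ has jump $\mu$. Since $\mathsf d(b+\psi)=0$, the function
$$
b'=\Ad\Psi_p^{-1}(b+\psi)
$$
is $\alpha$-periodic. Consider it as a $1$-periodic function of $y=x/\alpha+\varphi$. As $b$ is $1$-periodic in $x$, \eqref{diff} says that $a_{Df\,Y}=\mathsf db'$, where $\mathsf d$ now refers to $A_{f(p)}$.

Locally, $b(x)$ equals $\int d\mu(t)/(x-t)$ plus an analytic function. The quotient
$$
\frac{\Ad\Psi_p(x)^{-1}-\Ad\Psi_p(t)^{-1}}{x-t}
$$
is analytic, and passing from $x$ to $y$ multiplies the Cauchy kernel by $\alpha^{-1}$. So $b'$ has jump $\alpha^{-1}\mu'$, and the claim follows from (b).
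\end{proof}

For a chain, write $f^{j,k}=f_{k-1}\circ\dots\circ f_j$.

\begin{prop}\label{hyp}
Fix a chain and a nonzero invariant measure $\mu$ at $p_0$. Let $\xi_k=Df^{0,k}\xi(\mu)$ and $Z_k=Df^{0,k}Z$. Then
$$
\|\xi_k\|\asymp\frac{|\mu|}{\beta_kN_k},\qquad\|Z_k\|\asymp N_k,\qquad\|Df^{j,k}(p_j)\|\asymp\frac{N_k}{N_j},
$$
and the angle between the lines $\R\xi_k$ and $\R Z_k$ is bounded from below.
\end{prop}
\begin{proof}
Assume that $|\mu|=1$. Let $\mu_k$ be obtained from $\mu$ by $k$ applications of Lemma \ref{measures}(d). It is the image of $\Ad\Phi_k^{-1}d\mu$ under $x\mapsto x/\beta_k+\varphi_k$. By Proposition \ref{growth} and invariance,
$$
N_k|\mu_k|\asymp\int_{[0,\beta_k)}\big\langle X_k([-K_0n_k,K_0n_k],x),\Ad\Phi_k^{-1}d\mu\big\rangle=\sum_{|j|\le K_0n_k}\big|\mu([0,\beta_k)+j\alpha)\big|\asymp1.
$$
In the last step we used that these intervals cover $\T$ with bounded multiplicity.

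Now $\xi_k=\beta_k^{-1}\xi(\mu_k)$ has the stated size, and decays exponentially by \eqref{gain}. The number $|\mu_k[\xi_k]|$ does not depend on $k$ and tends to zero, so $\mu_k[\xi_k]=0$. The functional $\mu_k[\cdot]$ has norm $\asymp N_k^{-1}$, and $|\mu_k[Z_k]|=|\mu[Z]|\asymp1$. Hence
$$
Z_k=Z_k^\perp+c_k\xi_k,\qquad Z_k^\perp\perp\xi_k,\quad\|Z_k^\perp\|\asymp N_k.
$$
Since $Df_k$ is bounded, $|c_{k+1}-c_k|\lesssim N_k/\|\xi_k\|$. Summing and using \eqref{gain}, we get $\|c_k\xi_k\|\lesssim N_k$. This proves the claims about $Z_k$ and the angle, and these imply the estimate of $Df^{j,k}$.
\end{proof}

\subsection{Stable curves}
\begin{lemma}\label{distortion}
If $A,\wt A\in\Crit_\alpha$ are asymptotic, then $w_n(A,x)\asymp w_n(\wt A,\wt x)$.
\end{lemma}
\begin{proof}
Take a chain $(f_k,p_k)$ for $A$. By part (i), for $k\ge k_0$ the class $\cR^k\wt A$ has a unique representative $\wt p_k$ near $p_k$, and $|\wt p_k-p_k|$ decays exponentially. Uniqueness gives $f_k(\wt p_k)=\wt p_{k+1}$. After adding $k_0$ initial steps, we thus get a chain for $\wt A$. Let $\wt N_k$ be the corresponding numbers.

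The norms $\epsilon_j=\|Df_j(\wt p_j)-Df_j(p_j)\|$, computed in local coordinates, are summable. By Duhamel's formula and Proposition \ref{hyp}, the numbers $u_k=\|Df^{k_0,k}(\wt p_{k_0})\|/N_k$ satisfy
$$
u_k\le C+C\sum_{k_0\le j<k}\epsilon_ju_j.
$$
So they are bounded, and $\wt N_k\lesssim N_k$. By symmetry, $\wt N_k\asymp N_k$. Now apply Proposition \ref{growth}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}(ii)--(iv)]
Part (ii) follows from Lemma \ref{steps}, Proposition \ref{hyp} and \eqref{gain}.

For (iii), let $p$ be critical with $|s(p)|\le1$, and take a chain starting at $p$ with the constants of Lemma \ref{steps}. The maps $f_k$ are uniformly $C^2$, and their derivatives have a uniformly hyperbolic splitting. The Hadamard--Perron theorem for sequences of maps \cite[Theorem 6.2.8]{KH} gives a $C^1$ curve $V_p$ through $p$, of size bounded from below, such that
$$
|f^{0,k}(\lambda)-p_k|\le C\theta_1^k,\qquad\lambda\in V_p,
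$$
for some $\theta_1<1$. After a uniform shrinking, its tangent lines are as close to $\R\xi_0$ as we wish. The angle between $\xi_0$ and $Z$ is bounded from below, and $Z$ spans $\ker ds$. So $V_p$ contains a graph over the interval $|s-s(p)|\le\delta_1$, where $\delta_1>0$ depends only on $\cA$.

Let $\lambda\in V_p$. By \eqref{Lrho},
$$
L(\alpha,A_\lambda,0)=\beta_kL(\alpha_k,A_{f^{0,k}(\lambda)},0)\to0,
$$
so $\lambda$ is critical. Likewise, the variation of a continuous lift of $\varrho$ along $V_p$ is $\beta_k$ times its variation along $f^{0,k}(V_p)$. The oscillation of the lift on the latter curve is bounded, so $\varrho$ is constant on $V_p$.

Using finitely many curves $V_p$ in succession, we can therefore move $s$ to any value in $[-1,1]$. Along the way the cocycle stays critical, keeps its rotation number, and remains asymptotic to $A$. At $s=0$, after applying $\iota$ if necessary, it is a Harper cocycle that is not uniformly hyperbolic. So its energy lies in $\Sigma_\alpha$. Moving from $s=0$ to $s=\pm1$, applying $\tau$, and returning from $s=\mp1$ to $s=0$ changes $\varrho$ by $\alpha$ or by $-\alpha$, as we choose. This proves (iii).

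For (iv), suppose first that $\varrho(A)\notin\alpha\Z$. By gap labelling, exactly one point of $\Sigma_\alpha$ has rotation number $\varrho(A)$. By (iii), $A$ and $\wt A$ are asymptotic, and Lemma \ref{distortion} applies.

If $\varrho(A)\in\alpha\Z$, take $\varrho_0=0$. Then each of $A$, $\wt A$ is asymptotic to the Harper cocycle at $\max\Sigma_\alpha$ or at $\min\Sigma_\alpha=-\max\Sigma_\alpha$. These two cocycles have the same $w_n$ up to a shift of $x$, because
$$
S_{-E}(x+\tfrac12)=-\diag(1,-1)S_E(x)\diag(1,-1).
$$
Finally, \eqref{regular} follows from Proposition \ref{growth}.
\end{proof}

\section{Proofs of the corollaries}
\begin{proof}[Proof of Corollary \ref{cor_1}]
We use a length scale of the type introduced by Jitomirskaya and Last \cite{JL} and applied to dynamics in \cite{KKL}. Fix a critical Harper cocycle $S$ with $-\varrho(S)\in\mathfrak n$, and define
$$
w(n)=w_n(S,0),\qquad\ell(T)=\min\{n\ge2\colon w(n)\ge T\}.
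$$
By \eqref{regular}, $w(\ell(T))\asymp T$ and
\beq\label{ell_reg}
K^{1/\gamma_2}\lesssim\ell(KT)/\ell(T)\lesssim K^{1/\gamma_1},\qquad K,T\ge1.
\eeq

Let $v$ and $E$ be as in the statement. Put $\eta=1/T$, $z=E+i\eta$ and $\ell=\ell(T)$. For an interval $I=[a,b]\subset\Z$ with $|I|\ge2$, let $\Omega_I(z)$ be the strictly triangular matrix with entries
$$
\det(z-H(x)|_{(j,k)}),\qquad a\le j<k\le b,
$$
where the empty determinant is $1$. In a basis of solutions of $H(x)u=zu$ with Wronskian one, the form $\|u\|_I^2=\sum_{n\in I}|u(n)|^2$ has determinant $\|\Omega_I(z)\|^2$, by the Cauchy--Binet formula. Theorem \ref{main}(iv) therefore gives
$$
\|\Omega_I(E)\|\asymp w(|I|),
$$
uniformly in $x$ and $I$. The entries are polynomials in $z$ with real zeros, so $\|\Omega_I(z)\|\ge\|\Omega_I(E)\|$. Variation of constants gives $\Omega_I(z)=\Omega_I(E)+i\eta\,\Omega_I(E)\Omega_I(z)$, whence
\beq\label{volterra}
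\|\Omega_I(z)\|\le2\|\Omega_I(E)\|\quad\text{if}\quad\eta\|\Omega_I(E)\|\le\tfrac12.
\eeq

Let $u_+$ be the solution decaying at $+\infty$, and $P(a)=\sum_{n\ge a}|u_+(n)|^2$. The Hermitian forms $F_n(u)=-\im(\overline{u(n)}u(n+1))$ have determinant $-\frac14$ and satisfy
$$
F_{a-1}=F_b+\eta\|\cdot\|_I^2,\qquad F_b(u_+)=\eta P(b+1).
$$
Let $\lambda_1>0>-\lambda_2$ be the eigenvalues of $F_b$ relative to $\eta\|\cdot\|_I^2$. Comparing determinants, we get $\lambda_2=\lambda_1+1$ and $\lambda_1\lambda_2=(2\eta\|\Omega_I(z)\|)^{-2}$. For $|I|=\ell$, this yields $\lambda_1\lesssim1$. Hence $P(b+1)\lesssim\|u_+\|_I^2$, that is, $P(a+\ell)\le(1-c)P(a)$.

For the opposite bound, let $m=\lfloor c\ell\rfloor$, with $c$ so small that \eqref{volterra} applies to intervals of length $2m$. Let $I$ be such an interval and $I'$ its right half. The forms $\|\cdot\|^2_{I'}\le\|\cdot\|^2_I$ have comparable determinants, so they are comparable. This gives $P(a+m)\gtrsim P(a)$. Altogether,
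$$
e^{-Cn/\ell}\lesssim P(n)/P(0)\lesssim e^{-cn/\ell},\qquad n\ge0.
$$
The same holds at $-\infty$. On each half-line, $G_x(\cdot;z)$ is a multiple of the decaying solution. We conclude that $X_q(x,E,T)\asymp\ell$ and $L(z)\asymp1/\ell$.

Finally, let $\nu(t)=\cN(E+t)-\cN(E-t)$ and $\mathcal L(\eta)=L(E+i\eta)$. Since $L(E)=0$, the Thouless formula gives
$$
\mathcal L(\eta)=\int_0^\infty\frac{\eta^2\nu(t)}{t(t^2+\eta^2)}\,dt.
$$
In particular, $\nu\lesssim\mathcal L$. For $t\le\eta$ we have $\mathcal L(t)\lesssim(t/\eta)^{1/\gamma_2}\mathcal L(\eta)$ by \eqref{ell_reg}. For $t\ge\eta$ we have $\mathcal L(t)\le(t/\eta)\mathcal L(\eta)$ by Harnack's inequality. So, for a large fixed $K$, the range $\eta/K\le t\le K\eta$ contributes at least half of the integral. Thus $\nu(K\eta)\gtrsim\mathcal L(\eta)\ge\mathcal L(K\eta)/K$, which completes the proof of \eqref{scaling}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor_2}]
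Let $A$ be the Harper cocycle at $E_0$. The sequence $\alpha_k$ is eventually periodic. By \eqref{Lrho}, the rotation numbers of $\cR^kA$ lie in $d^{-1}(\Z+\alpha_k\Z)$ for a fixed integer $d$. So they take finitely many values modulo $\Z+\alpha_k\Z$. By the proof of Theorem \ref{main}(iv), each value corresponds to at most two classes of mutually asymptotic cocycles.

Hence there are $k$ and $m\ge1$ such that $\alpha_{k+m}=\alpha_k$, and $\cR^kA$ and $\cR^{k+m}A$ are asymptotic. The sequence $\cR^{k+jm}A$, $j\ge0$, then converges exponentially fast in $\mathcal M_{\alpha_k}$. Its limit is fixed by $\cR^m$, and we represent it by a point $p_*$ with $|s|\le1$.

Take an $m$-periodic chain starting at $p_*$, and let $F$ be the composition of its first $m$ maps. Put $\beta=\alpha_k\cdots\alpha_{k+m-1}$. By Proposition \ref{hyp} and \eqref{gain}, $p_*$ is a saddle point of $F$. Doubling $m$ if necessary, its multipliers are
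$$
\Lambda>\beta^{-1}\qquad\text{and}\qquad(\beta\Lambda)^{-1}<1.
$$
Propositions \ref{growth} and \ref{hyp} and Lemma \ref{distortion} give $w_n(A,x)\asymp\Lambda^j$ for $n\asymp\beta^{-j}$. This proves the first claim, with $\kappa=\log\beta^{-1}/\log\Lambda$.

Next, apply finitely many steps to the Harper line $t\mapsto(0,(E_0+t)/2,1)$, which is tangent to $Z$. We obtain a curve $\chi(t)$, with $\chi(0)$ on the local stable manifold of $p_*$ and as close to $p_*$ as we wish. The curve is transversal to this manifold by Proposition \ref{hyp}. By \eqref{Lrho} and Lemma \ref{frames}, $F^j\chi(t)$ is critical if and only if $E_0+t\in\Sigma_\alpha$.

A $C^2$ saddle in the plane is $C^1$-linearizable \cite{Ha}. In linearizing coordinates,
$$
F^j\chi(\Lambda^{-j}t)\to(ct,0),\qquad c\ne0,
$$
uniformly for small $t$. Put $\Sigma_j=\Lambda^j(\Sigma_\alpha-E_0)$. If a small $t$ is a limit point of a sequence $t_j\in\Sigma_j$, then $p=(ct,0)$ is critical, because the critical set is closed.

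Conversely, let $p=(ct,0)$ be critical. The curve $V_p$ from the proof of Theorem \ref{main}(iii), whose construction applies equally for $|s|\le2$, consists of critical points and is tangent to a vector $\xi(\mu)$. As $t\to0$, all limits of these directions are of the form $\xi(\mu_*)$ with $\mu_*$ invariant at $p_*$. By Proposition \ref{hyp}, this is the stable direction of $p_*$. So, for small $t$, the curve $V_p$ crosses the unstable axis transversally. It therefore contains points $F^j\chi(\Lambda^{-j}t_j)$ with $t_j\to t$, and these $t_j$ belong to $\Sigma_j$.

Thus the upper and lower Kuratowski limits of $\Sigma_j$ agree near zero. Both are invariant under multiplication by $\Lambda^{\pm1}$, so they agree everywhere. By \eqref{scaling} and the first claim, there is $K$ such that $\Sigma_\alpha$ meets $\{\eta/K\le|E-E_0|\le\eta\}$ for all small $\eta$. Hence the limit is not $\{0\}$.
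\end{proof}

\begin{thebibliography}{99}
\bibitem{Av} A. Avila, {\it Global theory of one-frequency Schr\"odinger operators}, Acta Math. 215 (2015), 1--54.
\bibitem{AK} A. Avila, R. Krikorian, {\it Reducibility or nonuniform hyperbolicity for quasiperiodic Schr\"odinger cocycles}, Ann. of Math. 164 (2006), 911--940.
\bibitem{BJK} S. Becker, S. Jitomirskaya, I. Krasovsky, {\it Critical almost Mathieu operator: hidden singularity, gap continuity, and the Hausdorff dimension of the spectrum}, arXiv:1909.04429.
\bibitem{BGS} J. Bellissard, I. Guarneri, H. Schulz-Baldes, {\it Phase-averaged transport for quasi-periodic Hamiltonians}, Comm. Math. Phys. 227 (2002), 515--539.
\bibitem{Bi} G. D. Birkhoff, {\it The generalized Riemann problem for linear differential equations and the allied problems for linear difference and $q$-difference equations}, Proc. Amer. Acad. Arts Sci. 49 (1913), 521--568.
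\bibitem{BF} V. Buslaev, A. Fedotov, {\it On the difference equations with periodic coefficients}, Adv. Theor. Math. Phys. 5 (2001), 1105--1168.
\bibitem{Fu} A. Furman, {\it On the multiplicative ergodic theorem for uniquely ergodic systems}, Ann. Inst. H. Poincar\'e Probab. Statist. 33 (1997), 797--815.
\bibitem{GPD} S. Ganeshan, J. H. Pixley, S. Das Sarma, {\it Nearest neighbor tight binding models with an exact mobility edge in one dimension}, Phys. Rev. Lett. 114 (2015), 146601.
\bibitem{GK} L. Ge, I. Kachkovskiy, {\it Ballistic transport for one-dimensional quasiperiodic Schr\"odinger operators}, arXiv:2009.02896.
\bibitem{GACR} M. Gon\c{c}alves, B. Amorim, E. V. Castro, P. Ribeiro, {\it Hidden dualities in 1D quasiperiodic lattice models}, SciPost Phys. 13 (2022), 046.
\bibitem{Ha} P. Hartman, {\it On local homeomorphisms of Euclidean spaces}, Bol. Soc. Mat. Mexicana 5 (1960), 220--241.
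\bibitem{HM} M. Hazewinkel, C. F. Martin, {\it A short elementary proof of Grothendieck's theorem on algebraic vectorbundles over the projective line}, J. Pure Appl. Algebra 25 (1982), 207--211.
\bibitem{HK} H. Hiramoto, M. Kohmoto, {\it Scaling analysis of quasiperiodic systems: generalized Harper model}, Phys. Rev. B 40 (1989), 8225.
\bibitem{Hof} D. R. Hofstadter, {\it Energy levels and wave functions of Bloch electrons in rational and irrational magnetic fields}, Phys. Rev. B 14 (1976), 2239.
\bibitem{JK} S. Jitomirskaya, H. Kr\"uger, {\it Exponential dynamical localization for the almost Mathieu operator}, Comm. Math. Phys. 322 (2013), 877--882.
\bibitem{JL} S. Jitomirskaya, Y. Last, {\it Power-law subordinacy and singular spectra. I}, Acta Math. 183 (1999), 171--189.
\bibitem{K} I. Kachkovskiy, {\it On the relation between strong ballistic transport and exponential dynamical localization}, arXiv:2001.01314.
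\bibitem{KH} A. Katok, B. Hasselblatt, {\it Introduction to the Modern Theory of Dynamical Systems}, Cambridge University Press, 1995.
\bibitem{KKL} R. Killip, A. Kiselev, Y. Last, {\it Dynamical upper bounds on wavepacket spreading}, Amer. J. Math. 125 (2003), 1165--1198.
\bibitem{Ko} H. Koch, {\it Golden mean renormalization for the almost Mathieu operator and related skew products}, J. Math. Phys. 62 (2021), 042702.
\bibitem{KK} H. Koch, S. Koci\'c, {\it Renormalization and universality of the Hofstadter spectrum}, Nonlinearity 33 (2020), 4381.
\bibitem{OP} S. Ostlund, R. Pandit, {\it Renormalization-group analysis of the discrete quasiperiodic Schr\"odinger equation}, Phys. Rev. B 29 (1984), 1394.
\bibitem{QW} Y. Qu, P. Wang, {\it Almost sure lower bound for the Hausdorff dimension of the spectrum of critical AMO}, arXiv:2611.33930.
\bibitem{SS} A. Szab\'o, U. Schneider, {\it Non-power-law universality in one-dimensional quasicrystals}, arXiv:1803.09756.
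\bibitem{WXYZZ} Y. Wang, X. Xia, J. You, Z. Zheng, Q. Zhou, {\it Exact mobility edges for 1D quasiperiodic models}, Comm. Math. Phys. 401 (2023), 2521--2567.
\end{thebibliography}
\end{document}
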